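\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\Diamond$\medskip}

\begin{document}

\title{The degree of irrationality of an arbitrary abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every complex abelian variety of dimension $g\ge 6$ has degree of irrationality at least $(4g+2)/3$. In particular the bound $g+1$ of Alzati and Pirola, which is sharp for $g\le 3$, is never attained for $g\ge 6$.
\end{abstract}

\section{Rational Covers of Projective Space}

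The \emph{degree of irrationality} $\irr(X)$ of a complex variety of dimension $g$ is the least degree of a dominant rational map $X\dashrightarrow\P^g$; see \cite{CM} for a survey. For an abelian variety $A$, {\sc Alzati} and {\sc Pirola} \cite{AP} used holomorphic forms to prove
\[\irr(A)\ge g+1 .\]
A related topological argument of {\sc Sommese} is recorded in \cite[\S4]{BE}.

In low dimension this bound is attained. Abelian surfaces with $\irr(A)=3$ were constructed by {\sc Tokunaga} and {\sc Yoshihara} \cite{TY}. {\sc Martin} \cite{M2} found an obstruction, and {\sc Huang}, {\sc Jiang} and {\sc Yang} \cite{HJY} recently classified these surfaces. They also note that the bound is sharp for $g=3$, since $E^3/\mu_4$ is rational for the elliptic curve with $j=1728$ \cite{COT,CT}. For the curve with $j=0$, the quotient $E^5/\mu_6$ is rationally connected \cite{KL}, and the quotient map again has degree $g+1$.

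Better bounds are known for \emph{very general} abelian varieties of dimension $g\ge3$. {\sc Martin} \cite{M1} obtained $g+2$, and {\sc Colombo, Martin, Naranjo} and {\sc Pirola} \cite{CMNP} obtained $(3g+1)/2$. Their proofs vary $A$ in moduli and do not apply to special varieties such as the examples above. This leaves the question whether $g+1$ is attained in every dimension, or at least in infinitely many. We know of no dimension in which it had been excluded. The answer is negative, by a margin that grows linearly with $g$.

\bigskip
\centerline{\bf Theorem}
\medskip
{\em Let $A$ be a complex abelian variety of dimension $g\ge 6$, and let $Y$ be a smooth projective variety of dimension $g$ with $H^0(Y,\Omega^p_Y)=0$ for all $p>0$. Then every dominant rational map $A\dashrightarrow Y$ has degree at least $(4g+2)/3$. In particular
\[\irr(A)\ge \frac{4g+2}{3}>g+1 .\]}

The example $E^5/\mu_6$ shows that the first statement fails for $g=5$.

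\section{The strategy}

If $\mu_n$ acts on $A$ by scalars and $n>g$, then $A/\mu_n$ has no holomorphic forms. But a scalar of order $n$ preserves a lattice only if $n\le 6$. A general map of small degree has no automorphisms, so we shall find a substitute for the scalar in a monodromy operator.

In the first step we show that the differentials at the points of a fibre lie on a rational curve in a Grassmannian. This resembles the lines through the fibres of maps from hypersurfaces \cite{BDELU}. In the second step the coordinate $t$ on this curve is shown to satisfy a differential equation with a rational first integral $z$, so that $A$ moves in a pencil on $Y\times\P^1$. In the third step we compare the pole orders in $t$ with the monodromy at $z=\infty$. The final estimate is of the kind used for finite quotients by {\sc Koll\'ar} and {\sc Larsen} \cite{KL}.

From now on we assume, for a contradiction, that $A\dashrightarrow Y$ has degree
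\[n=g+m,\qquad 3m\le g+1,\qquad g\ge 6 .\]
Let $k$ be an algebraic closure of $K=\C(Y)$, put $T^*=\Omega^1_{k/\C}$, and let $T$ be the dual $k$-vector space. Let $X$ be any smooth projective variety with a dominant rational map of degree $n$ to $Y$. The $n$ embeddings $\C(X)\to k$ turn a form $\eta$ on $X$ into forms $\eta_1,\dots,\eta_n\in\Lambda T^*$. The trace of a holomorphic form is holomorphic, so
\begin{equation}\label{trace}
\eta_1+\dots+\eta_n=0
\end{equation}
for holomorphic $\eta$ of positive degree. Given distinct $t_1,\dots,t_n\in k$, we put
\[P(t)=\prod_i(t-t_i),\qquad \tilde\eta(t)=\frac{P(t)}{P'(t)}\sum_i\frac{\eta_i}{t-t_i}.\]
Then $P'\tilde\eta$ is a polynomial in $t$ and $\tilde\eta(t_i)=\eta_i$. By \eqref{trace}, $\tilde\eta=O(1/t)$ at infinity.

\section{The rational curve through a fibre}

Suppose that $X$ carries holomorphic $1$-forms $\omega^1,\dots,\omega^g$ with non-zero product. They give isomorphisms $M_i=(\omega^1_i,\dots,\omega^g_i)$ from $T$ to $B:=k^g$.

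\head{Proposition 1:} We have $m\ge1$, and some element of $\C(X)$ has distinct conjugates $t_1,\dots,t_n$ with the following properties, where $M(t)=(\tilde\omega^1,\dots,\tilde\omega^g)$.
\begin{itemize}
\item[(i)] $(\eta^1\wedge\dots\wedge\eta^p)^\sim=\tilde\eta^1\wedge\dots\wedge\tilde\eta^p$ for all holomorphic $1$-forms $\eta^1,\dots,\eta^p$.
\item[(ii)] There are a subspace $B_1\subset B$ of dimension at least $g-m+1$ and linear maps $N,N':B_1\to T$, with $N'$ injective, such that $M(t)(Nv+tN'v)=v$.
\item[(iii)] $T\otimes k(t)$ is spanned by polynomial vectors of degree at most $m$ on which all holomorphic $1$-forms $\eta$ give polynomial values of $\tilde\eta$.
\item[(iv)] If $t_1',\dots,t_n'\in k$ and the $M_i^{-1}$ depend affinely on $t_i'$ on some subspace of dimension at least $g-m+1$, then $(t_i')$ and $(t_i)$ differ by an affine substitution.
\end{itemize}

\head{proof:} Complete the $\omega^j$ to a basis of $H^0(\Omega^1_X)$. The $i$-th embedding gives a linear map $T\to B'\oplus B$, where $B'$ accounts for the added forms. Let $\Gamma_i$ be its graph in $E=U\oplus B$, where $U=T\oplus B'$, and put $\Gamma_0=T$. For $i\ge1$, the space $\Gamma_i$ is also the graph of a map $N_i:B\to U$ with $T$-component $M_i^{-1}$. Fix a volume element of $T$, and let $[\Gamma_i]\in\Lambda^gE$ be its lift to $\Gamma_i$. Then \eqref{trace} says
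\[[\Gamma_1]+\dots+[\Gamma_n]=n[\Gamma_0].\]
We say that two subspaces \emph{meet} if their intersection is non-zero. Projecting along a complement of $\Gamma_l$ gives:
\begin{itemize}
\item[(a)] A subspace that meets all $\Gamma_i$ with $i\neq l$ also meets $\Gamma_l$.
\end{itemize}
This is the special position property of \cite{Ba,BP}. If $n\le g$, lifting independent vectors of $B$ to $\Gamma_1,\dots,\Gamma_n$ contradicts (a). So $m\ge1$.

\smallskip
\emph{Step 1: $\dim\ker(N_i-N_j)\le m-1$ for $i\ne j$. Hence $N_i-N_j$ has rank at least $g-m+1\ge 2m$.}

Join $i$ and $j$ if this kernel has dimension at least $m$. The Galois group acts transitively on the resulting graph, so the graph is regular. If it has an edge, then a maximal matching covers at least $n/2>2m-2$ vertices. So there are $m$ disjoint edges. Choose independent vectors in their $m$ kernels and complete them to a basis of $B$. Assign the $g-m$ new vectors to the $n-2m=g-m$ remaining indices. The lifts of this basis span a subspace that meets $\Gamma_1,\dots,\Gamma_n$ but not $\Gamma_0$, contrary to (a).

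As a consequence we obtain:
\begin{itemize}
\item[(b)] If $F$ meets $\Gamma_0$, misses exactly $r$ of the other $\Gamma_i$, and $\dim F+r\le 2m+1$, then $r=0$.
\end{itemize}
Indeed, let $F$ miss $\Gamma_l$. For each other missed $\Gamma_i$ in turn, enlarge $F$ by a vector of $\Gamma_i$ outside $F+\Gamma_l$. This is possible because $\Gamma_i$ has an image of dimension at least $2m$ in $E/\Gamma_l$. The result contradicts (a).

\smallskip
\emph{Step 2: Split the indices as $I\sqcup J$ with $|I|=g$, $|J|=m$. For general $(v_j)\in B^J$ there are $0\neq x\in T$ and scalars $a_{ij}$ with}
\begin{equation}\label{common}
x=\sum_{j\in J}a_{ij}(N_j-N_i)v_j\qquad\text{for all } i\in I .
\end{equation}
We combine vectors and covectors, as in the pole assignment argument of {\sc Kimura} \cite{Ki}. Put $\hat v_j=(N_jv_j,v_j)\in\Gamma_j$, and let $F_0$ be the span of the $\hat v_j$. Let $U_i$ be the span of the vectors $(N_j-N_i)v_j$. By Step 1 these are independent, so $F_0$ does not meet $\Gamma_i$ for $i\in I$.

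Let $\Xi_i\subset T^*$ be the annihilator of $U_i\cap T$. Suppose that $T^*$ has a basis $\xi_i\in\Xi_i$, $i\in I$. Extend $\xi_i$ to $E$ so that it kills $U_i$ and $\Gamma_i$, and therefore $F_0$. The common kernel of the $\xi_i$ then meets $\Gamma_1,\dots,\Gamma_n$ but not $\Gamma_0$, which is impossible.

By {\sc Rado}'s theorem \cite{Ra}, subspaces have independent representatives if any $r$ of them span a space of dimension at least $r$. So there is $I'\subset I$ with $\dim\sum_{i\in I'}\Xi_i<|I'|\le g$. As $\dim\Xi_i\ge g-m$, we have $|I'|\ge g-m+1$. Take $0\ne x\in T$ killed by these $\Xi_i$. Then $x\in U_i$ for $i\in I'$, so $F_0+kx$ meets $\Gamma_0$ and misses at most $m-1$ of the other $\Gamma_i$. By (b) it meets all of them, which gives \eqref{common}.

\smallskip
\emph{Step 3: Linearisation.}

Choose an irreducible variety of solutions $(v,a,x)$ of \eqref{common} with $x\neq0$ that dominates $B^J$. At its general point, every tangent vector of $B^J$ lifts. Differentiate \eqref{common} in the direction of $v_j$, and subtract the equations for $i$ and $i'$. We find that
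\[a_{ij}(N_j-N_i)-a_{i'j}(N_j-N_{i'})\]
has its image in $U_i+U_{i'}$. This space has dimension at most $2m-1$, since $x\in U_i\cap U_{i'}$. By Step 1, either $a_{ij}=a_{i'j}=0$, or both are non-zero and their ratio lies in a fixed finite set. Therefore $a_{ij}=\lambda_{ij}b_j$ with constants $\lambda_{ij}\ne0$ and functions $b_j$.

Let $J_0\ne\emptyset$ be the set of $j$ with $b_j\not\equiv0$. Consider the linear space
\[\cV=\Bigl\{(v_j)\in B^{J_0}:\ \sum_j\lambda_{ij}(N_j-N_i)v_j\text{ lies in $T$ and is independent of }i\in I\Bigr\}.\]
It meets the general orbit of the torus $(k^*)^{J_0}$ and is stable under the diagonal $k^*$. So it has codimension at most $m-1$, and it projects onto each factor $B$.

Fix $j\in J_0$ and let $B_1$ be the intersection of $\cV$ with the $j$-th factor. Then $\dim B_1\ge g-m+1$, and there is a linear map $N':B_1\to T$ with
\begin{equation}\label{linear}
N_iv=N_jv+t_iN'v\qquad(v\in B_1)
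\end{equation}
for $i\in I\cup\{j\}$, where $t_j=0$ and $t_i=-1/\lambda_{ij}$. By Step 1, $N'$ has rank at least $g-2m+2\ge2$.

If $N'v\ne0$, then by (b) the plane spanned by $(N_jv,v)$ and $N'v$ meets every $\Gamma_i$. So $(N_i-N_j)v$ is a multiple of $N'v$ for every $i$. The factor is independent of $v$, because $N'$ has rank at least $2$. Thus \eqref{linear} holds for all $i$. The $t_i$ are distinct by Step 1, and $N'$ is injective by (a).

Two subspaces of $B$ of dimension at least $g-m+1$ share a non-zero vector. Evaluating on it proves (iv). Applying (iv) to the other choices of $j$, we may rescale so that $\lambda_{ij}=1/(t_j-t_i)$ for all $j\in J_0$.

\smallskip
\emph{Step 4: The curve.}

Put $\Pi(t)=\sum_i[\Gamma_i]\,P(t)/(t-t_i)$. This polynomial has degree $n-1$ and leading coefficient $n[\Gamma_0]$. Call $w\in E[t]$ \emph{adapted of degree $e$} if $\deg w\le e$, its coefficient of $t^e$ lies in $\Gamma_0$, and $w(t_i)\in\Gamma_i$ for all $i$. In that case
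\[w\wedge\Pi=P\,\Upsilon,\qquad \deg\Upsilon\le e-2 .\]
For $v\in B_1$ the vector $\ell_v=(N_jv+tN'v,v)$ is adapted of degree $1$, so $\ell_v\wedge\Pi=0$. For $(v_j)\in\cV$ with common value $x$, the vector
\[w=\prod_{j\in J}(t-t_j)\cdot\Bigl(x+\sum_{j\in J_0}\frac{\hat v_j}{t-t_j}\Bigr)\]
is adapted of degree $m$. The values $w(t_j)$ span $\Gamma_j$ for $j\in J_0$, so $g$ of these vectors are independent over $k(t)$.

We claim that $\Upsilon=0$ for each such $w$. Let $a=\dim B_1$, and write $\ell_v=x_r+ty_r$, $r=1,\dots,a$, for $v$ in a basis of $B_1$. The $x_r$ and $y_r$ are part of a basis of $E$, and $(x_r+ty_r)\wedge\Upsilon=0$. Hence every monomial of $\Upsilon$ contains $x_r$ or $y_r$. If it contains $x_r$ but not $y_r$, then replacing $x_r$ by $y_r$ multiplies its coefficient by $t$. A monomial has $g+1$ factors, so it contains exactly one of $x_r,y_r$ for at least $2a-g-1$ values of $r$. So $\Upsilon\ne0$ would give $\deg\Upsilon\ge 2a-g-1\ge m$, which proves the claim.

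Thus $\Pi$ is divisible by $g$ independent vectors and is decomposable. Its component in $\Lambda^gT$ is $P'$, so $\Pi/P'$ is the Pl\"ucker vector of the graph defined by the $\tilde\eta$. Comparing components gives (i). This graph contains the vectors $\ell_v$ and $w$, which gives (ii) and (iii).

Finally, by (iv) the span of $(1,\dots,1)$ and $(t_1,\dots,t_n)$ in $k^n=\C(X)\otimes_Kk$ is Galois stable. After an affine substitution, the $t_i$ are therefore the conjugates of an element of $\C(X)$.\done

Let $\cR_X\subset\Lambda T^*\otimes k(t)$ be the $k[t]$-algebra generated by $T^*$ and the $\tilde\eta$. Its part $\cR_X^1$ of degree one is free of rank $g$, and $\cR_X=\Lambda\cR^1_X$. By (i), $P'\Phi$ is a polynomial for every $\Phi\in\cR_X$. If $\Phi=O(t)$, partial fractions therefore give
\begin{equation}\label{partial}
\sum_i\frac{\Phi(t_i)}{t-t_i}=\frac{P'}{P}\,\Phi-n\lim_{t\to\infty}\frac{\Phi}{t}.
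\end{equation}

\section{The differential equation}

We now take $X=A$, with $\omega^1,\dots,\omega^g$ a basis of $H^0(\Omega^1_A)$, and write $\cR=\cR_A$.

\head{Proposition 2:} There is $q\in\cR^1$ with $q=O(t)$ and $q(t_i)=dt_i$. There is a closed rational $1$-form $\gamma$ on $Y$ such that
\begin{equation}\label{beta}
d\log P+\gamma=\frac{P'}{P}\,(dt-q)
\end{equation}
and, for every holomorphic $1$-form $\omega$ on $A$,
\begin{equation}\label{theta}
\sum_i\omega_i\wedge d\log(t-t_i)=\tilde\omega\wedge(d\log P+\gamma).
\end{equation}

\head{proof:} Since $P'\Lambda^g\cR^1\subset\Lambda^gT^*[t]$, the quotient $\cR^1/T^*[t]$ has dimension at most $n-1$. So the pairs $\chi,\varphi\in B^*$ for which $\xi=(\chi+t\varphi)M(t)$ is a polynomial form a space of dimension at least $2g-n+1=g-m+1$. As $M=O(1/t)$, such a $\xi$ is constant in $t$, and $\varphi$ determines $\chi$.

The pairing of these $\varphi$ with $B_1$ has rank at least $g-2m+2\ge2$. Choose $\varphi^1,\varphi^2$ dual to two vectors of $B_1$ and put $\psi^r=\varphi^rM(t)$. Evaluation on the corresponding vectors $Nv+tN'v$ shows that $\psi^1,\psi^2$ are part of a basis of $\cR^1$. It also shows that they are independent at each $t_i$, and that $t\psi^1,t\psi^2$ have independent limits at infinity.

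Differentiate the relation $(\chi^r+t_i\varphi^r)M_i=\xi^r$. The entries of $M_i$ are closed, so
\[dt_i\wedge\psi^r(t_i)=\Phi^r(t_i),\qquad \Phi^r:=d\xi^r-(d\chi^r+t\,d\varphi^r)\wedge M(t).\]
Here $\Phi^r\in\cR$ and $\Phi^r=O(1)$. The forms $\psi^r\wedge\Phi^s+\psi^s\wedge\Phi^r$ vanish at every $t_i$, so they vanish identically by \eqref{partial}. Taking $r=s$ gives $\Phi^r=q^r\wedge\psi^r$ with $q^r\in\cR^1$. Taking $r\ne s$ gives $(q^1-q^2)\wedge\psi^1\wedge\psi^2=0$. After adding a multiple of $\psi^r$ to $q^r$, we have $q^1=q^2=:q$. A covector is determined by its products with two independent covectors. Hence $q(t_i)=dt_i$ and $q=O(t)$.

Put $\gamma=-n\lim q/t$. Formula \eqref{partial} for $q$ gives \eqref{beta}. The same formula for $\tilde\omega$ and $\tilde\omega\wedge q$ then gives \eqref{theta}. Equation \eqref{theta} determines $\gamma$, so $\gamma$ is defined over $K$. Its left side is closed, whence $\tilde\omega\wedge d\gamma\wedge(d\log P+\gamma)=0$. The terms containing $dt$ give $\tilde\omega\wedge d\gamma=0$ for all $\omega$. As $g\ge3$, we get $d\gamma=0$.\done

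\section{Residues}

Move the terms $\tilde\omega\wedge d\log(t-t_j)$ in \eqref{theta} to the left and restrict to $t=t_i$. This gives
\begin{equation}\label{star}
\omega_i\wedge\gamma=\sum_{j\ne i}(\omega_j-\omega_i)\wedge d\log(t_i-t_j).
\end{equation}
The next lemma uses only \eqref{trace} and \eqref{star}. So it applies to any $X$ and any holomorphic $1$-form for which \eqref{theta} holds.

Let $D$ be a prime divisor on a smooth projective variety whose function field contains the Galois closure of $\C(X)/K$. Let $\ord$ be a positive multiple of its valuation, and normalise residues so that $d\log h$ has residue $\ord h$. Write $\bar\omega_j$ for the restriction of $\omega_j$ to $D$. Put $o_j=\ord(t_j-t_1)$, with $o_1=\infty$. For real $\rho$, let $\av(\rho)$ be the mean of the $\bar\omega_j$ with $o_j\ge\rho$, and put
\[\phi(\rho)=\sum_j\min(\rho,o_j).\]

\head{Lemma:} Suppose that $\gamma$ has at most a logarithmic pole along $D$, with residue $\lambda$. Then
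\begin{equation}\label{res}
(\lambda+\phi(\rho))\av(\rho)=\sum_j\min(\rho,o_j)\,\bar\omega_j .
\end{equation}
The function $\av$ can jump only at the solution $\rho_0$ of $\lambda+\phi(\rho_0)=0$. It equals $0$ for $\rho\le\rho_0$ and $\bar\omega_1$ for $\rho>\rho_0$. If there is no solution, then $\bar\omega_1=0$.

\head{proof:} Take residues in \eqref{star} and average over the $i$ with $o_i\ge\rho$. The terms with $o_j\ge\rho$ cancel, and $\ord(t_i-t_j)=o_j$ for the others. So $\lambda\av=\sum_{o_j<\rho}o_j(\bar\omega_j-\av)$, which is \eqref{res}.

The right side of \eqref{res} is continuous in $\rho$, and $\phi$ is continuous and strictly increasing. The step function $\av$ is continuous from the left. It equals $0$ for $\rho\ll0$ by \eqref{trace}, and $\bar\omega_1$ for $\rho\gg0$. The remaining statements follow.\done

\head{Proposition 3:} After replacing $A\dashrightarrow Y$ by another map of the same degree that satisfies the same hypotheses, we have $\gamma=d\log c$ with $c\in K^*$.

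\head{proof:} Put $L=\C(A)$, viewed in $k$ through the first embedding.

\smallskip
\emph{Step 1: On $A$, the form $\gamma$ has logarithmic poles with integral residues.}

Let $D$ be a divisor of a model of the Galois closure that lies over a prime divisor of $A$. Normalise $\ord(L^*)=\Z$. The restriction $\bar M_1$ of $M_1$ to $D$ has rank $g-1\ge2$. By \eqref{star}, all $\omega_1\wedge\gamma$ have at most logarithmic poles along $D$, so the same holds for $\gamma$. By the Lemma, $\lambda=-\phi(\rho_0)$, and $\rho_0=\ord\pi$ for some $\pi=t_j-t_1$.

If $P(t_1+\tau)=\sum p_l\tau^l$, then $p_l\in L$ and $\phi(\rho)=\min_l(\ord p_l+l\rho)$. So it suffices to show that $\rho_0\in\Z$.

Substitute $t=t_1+\pi\tau$ in Proposition 1(i) and restrict to $D$. Then $M(t)$ becomes a function $\bar M(\tau)$ with
\[\Lambda^p\bar M(\tau)=\sum_{o_j\ge\rho_0}\frac{\Lambda^p\bar M_j}{\tau-\tau_j}\bigg/\sum_{o_j\ge\rho_0}\frac{1}{\tau-\tau_j},\]
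where $\tau_j$ is the restriction of $(t_j-t_1)/\pi$. The Lemma gives $\bar M(\infty)=0$ and $\bar M(0)=\bar M_1$. Thus $\Lambda^{g-1}\bar M$ is non-zero, and it vanishes at infinity to order at most $n-1$.

If $\rho_0\notin\Z$, then some element $\iota$ of the inertia group over $L$ multiplies $\pi$, to leading order, by a root of unity $\zeta\ne1$. It acts trivially on $D$, so $\bar M_{\iota j}=\bar M_j$ and $\tau_{\iota j}=\zeta\tau_j$. Hence $\bar M(\zeta\tau)=\bar M(\tau)$, and $\bar M=O(\tau^{-2})$. This gives $2(g-1)\le n-1$, contrary to $n\le(4g+1)/3$.

Locally on $A$, the form $\gamma$ is therefore the logarithmic derivative of a meromorphic function. It follows that $\gamma$ has logarithmic poles with rational residues on $Y$. As $h^{1,0}(Y)=0$, a multiple of the residue divisor is principal, and $r\gamma=d\log c$ for some $c\in K^*$ and $r\ge1$.

\smallskip
\emph{Step 2: The case where $L$ contains no non-trivial cyclic extension of $K$.}

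Then $L(c^{1/r})$ has degree $n$ over $K(c^{1/r})$. By Step 1 it is the function field of an \'etale cover $\tilde A$ of $A$, which is an abelian variety. The Galois group of $K(c^{1/r})/K$ acts on $\tilde A$ by translations. So every holomorphic form on a smooth projective model $\tilde Y$ of $K(c^{1/r})$ is invariant. It descends to $Y$, and hence vanishes if it has positive degree. We replace our map by $\tilde A\dashrightarrow\tilde Y$. This does not change $t_i$, $q$ or $\gamma$.

\smallskip
\emph{Step 3: The case where $L$ contains a cyclic extension $K_1/K$ of prime degree $\ell$.}

Put $b=n/\ell$, so that $b\le n/2\le g-m+1$. Put $T_1=M_1^{-1}B_1$. Consider the restrictions to $T_1$ of the $b$ maps $M_i$ whose embeddings agree with the first one on $K_1$. They are elements of the commutative algebra $\bigoplus_p\Lambda^pT_1^*\otimes\Lambda^pB$. The $b$-th power of the first is non-zero. By Newton's identities, their $p$-th power sum is non-zero for some $1\le p\le b$.

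So some holomorphic $p$-form $\epsilon$ on a smooth projective model of $K_1$ does not vanish on $T_1$. We may take $\epsilon$ to be an eigenform for the Galois group. Its character is non-trivial, since $Y$ has no holomorphic $p$-forms. Its pull-back $\alpha$ to $A$ has constant coefficients, does not vanish on $B_1$, and satisfies $M_i^*\alpha=\zeta_i\epsilon$. Here each $\ell$-th root of unity occurs among the $\zeta_i$.

Choose $v_1,\dots,v_p\in B_1$ with $\alpha(v_1,\dots,v_p)=1$ and put
\[u(t)=\epsilon(Nv_1+tN'v_1,\dots,Nv_p+tN'v_p).\]
Then $u(t_i)=\zeta_i^{-1}$ and $\deg u\le b$. So $\deg u=b$ and $u^\ell-1=c'P$ for some $c'\in k^*$. The Galois group multiplies $u$ by $\ell$-th roots of unity, so $c'\in K$.

Put $\delta=\gamma-d\log c'$, and let $d_Y$ denote differentiation of the coefficients. Equation \eqref{beta} becomes
\[(u^\ell-1)\,\delta=-\ell\,u^{\ell-1}(d_Yu+u'q).\]
Evaluate this on a vector $w$ from Proposition 1(iii). The polynomial $\delta(w)$ has degree at most $m$ and is divisible by $u^{\ell-1}$, which has degree $n-b>m$. So $\delta=0$ and $\gamma=d\log c'$.\done

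\section{The pencil}

Put $z=cP\in K[t]$. Equation \eqref{beta} now reads
\begin{equation}\label{dz}
dz=cP'\,(dt-q).
\end{equation}
Let $W$ be a smooth projective model of $Y\times\P^1$ on which $z$ is a morphism to $\P^1$, with fibres $X_s$. The polynomial $P$ is irreducible over $K$, so the Stein factorisation of $z$ has a single reduced point over $0$. Hence the general $X_s$ is smooth and irreducible, and it has degree $n$ over $Y$.

\head{Proposition 4:} Fix a general $s$. The holomorphic $1$-forms $\eta$ on $X_s$ extend linearly to rational $1$-forms $\tilde\eta$ on $W$, without $dt$-component, such that:
\begin{itemize}
\item[(i)] $\tilde\eta\wedge d\log(z-s)$ is holomorphic outside $X_s$;
\item[(ii)] $P'\,\tilde\eta^1\wedge\dots\wedge\tilde\eta^g$ is a polynomial in $t$, for any $\eta^1,\dots,\eta^g$;
\item[(iii)] the forms $\tilde\omega^1,\dots,\tilde\omega^g$ are among the $\tilde\eta$.
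\end{itemize}

\head{proof:} We first let $X$ be either $A$, with $s=0$, or $X_s$. Let $t_i$ denote the roots of $z-s$. Suppose that a holomorphic $1$-form $\eta$ on $X$ satisfies
\begin{equation}\label{thetas}
\sum_i\eta_i\wedge d\log(t-t_i)=\tilde\eta\wedge d\log(z-s).
\end{equation}
We claim that this $2$-form is holomorphic outside $z^{-1}(s)$.

Take a prime divisor of $W$ with $\ord(z-s)\le0$, and a divisor $D$ above it after adjoining all the $t_i$. Number the roots so that $\rho=\ord(t-t_1)$ is maximal. Then $\ord(t-t_j)=\min(\rho,o_j)$. So the left side of \eqref{thetas} has at most a logarithmic pole along $D$, and its residue is the right side of \eqref{res}. The Lemma applies with $\gamma=d\log c$, and
\[\lambda+\phi(\rho)=\ord(z-s)\le0 .\]
So the residue vanishes, which proves the claim.

For $X=A$, the claim shows that the $\tilde\omega^j$ restrict to holomorphic forms on a general $X_s$. Their product is non-zero, so Proposition 1 applies to $X_s$. By parts (ii) for $A$ and (iv) for $X_s$, we may take as parameters the roots $t_i^s$ of $P-s/c$.

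Define $\tilde\eta$ with these parameters. The derivative of $P-s/c$ is again $P'$, so (ii) follows from Proposition 1(i). The polynomial $P'\tilde\omega^j$ has degree less than $n$ and is determined by its values at the $t_i^s$. This gives (iii).

In particular $q\in\cR_{X_s}$, and $dt_i^s=q(t_i^s)$ by \eqref{dz}. Formula \eqref{partial} for $X_s$, applied to $\tilde\eta$ and $\tilde\eta\wedge q$, now gives \eqref{thetas} for every $\eta$. The claim gives (i).\done

\section{The monodromy at infinity}

For large $|z|$ the fibres $X_z$ carry a polarised variation of Hodge structure with fibre $H=H^1(X_z,\Q)$. We use the notation $\sigma,\nu,\cF,\cF',e_j,\alpha_j,s_j$ of part {\bf A} of the appendix. Put
\[\kappa(x_1,\dots,x_{2g})=\int_{X_z}x_1\cup\dots\cup x_{2g}.\]
This form is rational and invariant under $\sigma$ and under $\exp(y\nu)$ for all $y\in\C$. It is non-zero by Proposition 4(iii).

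\head{Proposition 5:} The operator $\sigma$ has no eigenvalue $1$. If $\kappa(e_{j_1},\dots,e_{j_g},\cdot,\dots,\cdot)\neq0$, then $\alpha_{j_1}+\dots+\alpha_{j_g}<1$.

\head{proof:} By Proposition 4(i), each $\tilde\eta$ defines a section $\sum_j h_j(z)s_j(z)$ of the Hodge bundle for large $|z|$. The set $\{|z|>R\}\subset W$ has volume $O(R^{-\varepsilon})$ for some $\varepsilon>0$, and $\tilde\eta\wedge d\log(z-s)$ is holomorphic on it. By Fubini's theorem, the Hodge norm satisfies
\[\int_{|z|>R}\|\tilde\eta\|^2\,|dz/z|^2=O(R^{-\varepsilon}).\]
By part {\bf A}, the Laurent series of $h_j$ then has no term $z^l$ with $l\ge\alpha_j$. So $h_j$ is holomorphic at infinity.

Say that $\eta$ has \emph{order at least $\beta$} if the class of $\tilde\eta$ is $O(z^{-\beta}(\log z)^C)$ for some $C$, as $z\to+\infty$ along the real axis. Every $\eta$ has order at least $0$. Suppose that $\eta^1,\dots,\eta^g$ have orders at least $\beta_1,\dots,\beta_g$ and that $\theta=\tilde\eta^1\wedge\dots\wedge\tilde\eta^g\ne0$. Expressing the integral through $\kappa$ gives
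\[\int_{X_z}|\theta|^2=O\bigl(z^{-2(\beta_1+\dots+\beta_g)}(\log z)^{C}\bigr).\]
On the other hand, $P'\theta$ is a non-zero polynomial in $t$. Over a small general ball in $Y$, we have $|t|\asymp z^{1/n}$ on $X_z$. So the integral is at least a positive constant times $z^{-2(n-1)/n}$. Therefore
\begin{equation}\label{age}
\beta_1+\dots+\beta_g\le 1-\frac1n .
\end{equation}

Any non-zero $\tilde\eta$ has a non-zero product with $g-1$ of the $\tilde\omega^j$. So no non-zero $\eta$ has order at least $1$. Thus the map $\eta\mapsto(h_j(\infty))_j$ is injective, and by dimension it is bijective. For each $j$ there is then a form $\eta^{(j)}$ whose extension has class
\[z^{-\alpha_j}z^\nu(e_j+o(1)).\]
It has order at least $\alpha_j$, so $\alpha_j<1$. As $H_\C=\cF'\oplus\overline{\cF'}$, the first statement follows.

Under the hypothesis of the second statement, the invariance of $\kappa$ under $z^\nu$ shows that the extensions of $\eta^{(j_1)},\dots,\eta^{(j_g)}$ have a non-zero product. Now apply \eqref{age}.\done

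\head{proof of the Theorem:} The form $\kappa$ vanishes when more than $g$ arguments lie in $H^{1,0}(X_z)$. By invariance and passage to the limit, the same holds for $\cF$ and for $\cF'$. By conjugation it holds for $\overline{\cF'}$.

Choose eigenvectors $x_1,\dots,x_{2g}$ of $\sigma$, defined over a cyclotomic field, with $\kappa(x_1,\dots,x_{2g})\ne0$. Their eigenvalues $\mu_l$ are different from $1$. Since $\sigma$ and $\kappa$ are rational, we may replace all the $x_l$ by their conjugates under one Galois automorphism. By part {\bf B} of the appendix, we can do this so that
\[\|\mu_1\|+\dots+\|\mu_{2g}\|\ge 2g/6 .\]
Both $\cF'$ and $\overline{\cF'}$ are stable under $\sigma$. By multilinearity we may assume that each $x_l$ lies in one of them, and then exactly $g$ lie in each. After complex conjugation and renumbering if necessary, we have $x_1,\dots,x_g\in\cF'$ and
\[\|\mu_1\|+\dots+\|\mu_g\|\ge g/6 .\]
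Apply $\exp(-iy\nu)$ to all arguments and expand the first $g$ in the basis $e_j$. We obtain indices $j_1,\dots,j_g$ with $\kappa(e_{j_1},\dots,e_{j_g},\cdot,\dots,\cdot)\ne0$ and $e^{-2\pi i\alpha_{j_l}}=\mu_l$. As $\alpha_{j_l}\ge\|\mu_l\|$, Proposition 5 gives
\[g/6\le\alpha_{j_1}+\dots+\alpha_{j_g}<1 .\]
This contradicts $g\ge6$. Hence $3(n-g)\ge g+2$, that is, $n\ge(4g+2)/3$.\done

\head{Remarks:}

\smallskip\noindent
1) For $E^5\to E^5/\mu_6$ we have $P=t^6-b$ with $b\in K$, and all $\alpha_j$ equal $1/6$. Equality then holds in \eqref{age}.

\smallskip\noindent
2) For targets without holomorphic forms, the degree $g+1$ occurs for $g=1,2,3,5$ and for no $g\ge6$. We do not decide the case $g=4$.

\smallskip\noindent
3) The constant $4/3$ comes from the rank estimates in Propositions 1 and 3, and we do not claim that it is optimal. For Jacobians, {\sc Moretti} and {\sc Rojas} \cite{MR} prove the upper bound $2^g$. The true growth of the least degree of irrationality in dimension $g$ remains open.

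\section{Appendix}

\noindent{\bf A.} We use the following consequences of the monodromy theorem and of {\sc Schmid}'s nilpotent orbit theorem and norm estimates \cite{Sch}.

Consider a polarised integral variation of Hodge structure of weight one over $\{|z|>R\}$, with rational fibre $H$. In flat coordinates, one turn around the circle acts on single-valued sections by $\sigma\exp(\nu)$. Here $\sigma$ and $\nu$ are commuting rational operators, $\sigma$ has finite order, and $\nu$ is nilpotent. Put $z^\nu=\exp(\nu\log z/2\pi i)$. Then:
\begin{itemize}
\item[(i)] The limit $\cF=\lim z^{-\nu}H^{1,0}_z$ exists. It has a basis $e_j$ with $\sigma e_j=e^{-2\pi i\alpha_j}e_j$ and $0<\alpha_j\le1$.
\item[(ii)] Near infinity the Hodge bundle has a holomorphic frame $s_j$ with
\[s_j(z)=z^{-\alpha_j}z^\nu(e_j+o(1)),\]
uniformly for $0\le\arg z\le2\pi$.
\item[(iii)] In this sector, the Hodge norm and a fixed flat norm differ by at most a power of $\log|z|$.
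\item[(iv)] For a suitable real $y$, the space $\cF'=\exp(iy\nu)\cF$ satisfies $H_\C=\cF'\oplus\overline{\cF'}$.
\end{itemize}

\medskip\noindent{\bf B.} For a root of unity $\mu$, put $\|\mu\|=|\arg\mu|/2\pi\in[0,1/2]$. The following estimate is classical; compare \cite{KL}.

\head{Lemma:} If $\mu\neq1$, then the mean of $\|\mu'\|$ over the Galois conjugates $\mu'$ of $\mu$ is at least $1/6$.

\head{proof:} The product of the numbers $|1-\mu'|=2\sin(\pi\|\mu'\|)$ is a positive integer. So their arithmetic mean is at least $1$. The sine is concave and increasing on $[0,\pi/2]$, and $2\sin(\pi/6)=1$. The claim follows.\done

\end{document}
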